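\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\diam}{\operatorname{diam}}

\title{The Critical Parallelism of Stochastic Convex Optimization\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many workers can share a budget of $N$ stochastic gradients without losing the $1/\sqrt N$ statistical rate. For smooth convex problems on a network with spectral gap $\rho$, the best known answer is $\sqrt\rho\,N^{3/4}$, which is optimal for linear-span methods. We show that for arbitrary randomized algorithms in dimension $d$, with no limit on message size, the answer is
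\[
\widetilde\Theta\bigl(\sqrt\rho\,\max\{N^{3/4},\,N/d^{2/3}\}\bigr).
\]
The $N^{3/4}$ barrier can therefore be broken exactly when $d$ is below $N^{3/8}$. The upper bound is a method that learns the covariance of a Gaussian smoothing and attains the statistical rate, up to logarithms, in $\widetilde O(d^{2/3})$ batches of queries. The lower bound uses oracle noise to hide a convex wall built from an isotonic cone. We also settle the non-smooth problem, where sample-optimal methods need $\widetilde\Theta(\min\{N,(dN)^{1/3},d^{2/3}\})$ batches.
\end{abstract}

\section{Introduction}

Stochastic gradients are easy to compute in parallel, but optimization is adaptive: later queries depend on earlier answers. When $M$ workers split a budget of $N$ samples, only $N/M$ rounds remain in which to adapt.

The \emph{critical parallelism} is the largest $M$ for which the optimal error $1/\sqrt N$ \cite{agarwal} survives. For smooth convex objectives, accelerated minibatching shows that it is at least $N^{3/4}$ \cite{dekel,lan12}. Kluger, Attia and Koren \cite{kak} recently carried this scale to gossip networks. Their method supports $\sqrt\rho\,N^{3/4}$ workers, and they prove that no linear-span method does better on path graphs.

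This leaves open whether $N^{3/4}$ is a limit of the problem or of a class of methods. In sufficiently high dimension it is a limit of the problem \cite{graph,dg}. But the dimension required grows with $N$, so these bounds say nothing once the budget is large relative to the model. In that regime one can turn to cutting planes, which need only $\widetilde O(d)$ rounds. Their known stochastic versions, however, lose a factor of $d$ in samples \cite{sz,jst}. Randomized smoothing can be made sample-optimal, but it then takes $(dN)^{1/3}$ rounds \cite{resque}, more than the $N^{1/4}$ of plain acceleration.

In this paper we determine the critical parallelism in every dimension, up to logarithmic factors. A sample-optimal method needs $\min\{N^{1/4},d^{2/3}\}$ batches of queries, and that many suffice. On a network each batch costs $\rho^{-1/2}$ rounds.

\begin{table}[t]
\centering\small
\begin{tabular}{lll}
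\toprule
Method & Scope & Maximal parallelism\\
\midrule
DAT-SGD \cite{eisen} & gossip messages & $\rho\sqrt N$\\
DDA-SGD \cite{kak} & gossip messages & $\sqrt\rho\,N^{3/4}$\\
Lower bound \cite{kak} & linear-span methods, $d\gtrsim N^{1/4}$ & at most $\sqrt\rho\,N^{3/4}$\\
\midrule
\textbf{This work} (Theorem~\ref{thm:net}) & unrestricted messages & $\sqrt\rho\,N/d^{2/3}$\\
\textbf{This work} (Theorem~\ref{thm:lower}) & all algorithms, all $d$ & at most $\sqrt\rho\max\{N^{3/4},N/d^{2/3}\}$\\
\bottomrule
\end{tabular}
\caption{Number of workers compatible with the $1/\sqrt N$ rate for smooth convex objectives. Logarithms are omitted, and smoothness, radius, noise and heterogeneity are treated as constants.}
\end{table}

\subsection{Summary of contributions}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item We give a method that reaches error $\epsilon$ with $\widetilde O(\epsilon^{-2}+d)$ stochastic subgradients in $\widetilde O(d^{2/3})$ batches (Theorem~\ref{thm:par}). On a network it supports $\widetilde\Omega(\sqrt\rho\,N/d^{2/3})$ workers, with no assumption on data heterogeneity (Theorem~\ref{thm:net}).
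\item We prove that every randomized algorithm with $T\le\widetilde O(d)$ batches has error
\[
\widetilde\Omega\Bigl(\min\Bigl\{\frac{LR^2}{T^2},\ \frac{\sigma R}{\sqrt N}\cdot\frac{d}{T^{3/2}}\Bigr\}\Bigr),
\]
and that the same holds on networks with $T\approx1+\sqrt\rho\,N/M$ (Theorem~\ref{thm:lower}). Together with (i) and \cite{kak}, this determines the critical parallelism (Corollary~\ref{cor:crit}).
\item We obtain the corresponding tight result for Lipschitz objectives (Theorem~\ref{thm:lip}). Among sample-optimal methods, the depth $d^{1/3}\epsilon^{-2/3}$ of \cite{resque} is optimal for $d^{-1/2}\le\epsilon\le d^{-1/4}$. For smaller $\epsilon$ the optimal depth stays at $d^{2/3}$.
\end{enumerate}

\subsection{Related work}

\paragraph{Decentralized optimization.}
Scaman et al.\ \cite{scaman} identified the $\rho^{-1/2}$ cost of communication for span-based methods. The critical parallelism on networks was studied in \cite{eisen,kak}. Our lower bound splits a chain between two distant groups of workers, as in \cite{as,scaman,kak}.

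\paragraph{Parallel algorithms.}
Gaussian smoothing was introduced as a parallel tool in \cite{dbw}. Bubeck et al.\ \cite{bjlls} reached depth $d^{1/3}\epsilon^{-2/3}$ and asked how much work is needed at optimal depth. Carmon et al.\ \cite{resque} attained that depth with $\widetilde O(d^{1/3}\epsilon^{-2/3}+\epsilon^{-2})$ stochastic queries; see also \cite{jst}. We borrow importance-weighted gradient estimates from \cite{bjlls,resque} and ball acceleration from \cite{ball}. Our version of the latter uses ideas from gradient sliding and anytime averaging \cite{lan16,cutkosky,game}. Those parallel methods fix an isotropic smoothing. What is new here is to learn its covariance within the optimal sample budget.

\paragraph{Parallel lower bounds.}
Nemirovski's construction \cite{nem} forces about $d^{1/3}$ rounds. The wall function of \cite{bjlls} raises this to $\sqrt d$ by hiding all future directions exactly. We use a wall that leaks a little, and conceal the leak with noise. Concealment by rare large replies appears in \cite{acd,wbss}, and our oracle arranges such replies as a multilevel estimator \cite{giles}. We also use the familiar fact that a monotone cone has logarithmic statistical dimension \cite{almt}, in a form proved below.

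\section{Problem setup}

The goal is to minimize $f=\frac1M\sum_{i=1}^Mf_i$, where each $f_i:\R^d\to\R$ is convex and $L$-smooth, and $f$ has a minimizer with $\norm{x^\star}\le R$. Worker $i$ has an oracle $G_i(x,\xi)$ with mean $\nabla f_i(x)$ and variance at most $\sigma^2$. Each call uses a fresh independent seed $\xi$.

\paragraph{Decentralized communication.}
The workers form a graph that supports a symmetric doubly stochastic matrix $P$ with $1-\lambda_2(P)\ge\rho$. In each of $S$ rounds, a worker makes at most one oracle call and then sends a message to its neighbors. We charge $N=MS$ samples, whether or not all are used. As in the lower-bound model of \cite{kak}, messages and local computation are unlimited. Unlike there, algorithms may be randomized and may query any point.

\paragraph{Parallel model.}
We also consider a single function and oracle, queried in $T$ batches of $M$ simultaneous calls, with $N=MT$. In the \emph{Lipschitz} problem, smoothness and bounded variance are replaced by
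\begin{equation}\label{eq:lip}
\E\,G(x,\xi)\in\partial f(x),\qquad \E\norm{G(x,\xi)}^2\le V^2 .
\end{equation}

\paragraph{Notation.}
For matrices, $\norm\cdot$, $\norm\cdot_F$ and $\norm\cdot_1$ are the operator, Frobenius and nuclear norms. The letters $g,g'$ denote independent standard Gaussian vectors. The letter $C$ denotes a sufficiently large universal constant. Unless stated otherwise, $\ell=\log_2(64dN)$, and tildes hide powers of $\ell$.

\section{Algorithm}\label{sec:alg}

We describe the method for the Lipschitz problem with $R=V=1$. Here $x^\star$ minimizes $f$ over the unit ball and $f^\star=f(x^\star)$. The state consists of a center $c$ in the unit ball, an invertible matrix $A$ and a level $h$. At the start of each phase,
\begin{equation}\label{eq:inv}
\E f(c+Ag)-f^\star\le h,\qquad \norm{A^{-1}(x^\star-c)}\le D,\qquad \norm A\le 4/D,
\end{equation}
where $D=\widetilde O(d)$. The first condition says that smoothing by $A$ is affordable. The second says that the solution is at most $D$ smoothing radii away, so ball acceleration reaches it in $D^{2/3}$ batches. The third keeps the sample cost optimal.

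In the coordinates of the current state, write
\begin{gather*}
\varphi(x)=\frac{f(c+Ax)-f^\star}{h},\qquad u=A^{-1}(x^\star-c),\\
\cX=\{x:\norm x\le 2D,\ \norm{c+Ax}\le1\},\qquad F_a(x,B)=\E\,\varphi(x+ag+Bg').
\end{gather*}
The algorithm does not know $f^\star$ or $u$. It uses only the stochastic subgradients $A^\top G(c+Ax,\xi)/h$ of $\varphi$.

Halving $h$ requires a narrower Gaussian, which would break the distance bound. Each phase therefore first builds up slack, recorded in a covariance $\Sigma$ with $I\preceq\Sigma\preceq\Lambda I$. It selects $k$ orthonormal directions $E\in\R^{d\times k}$ in which $\Sigma$ is small, and solves the convex \emph{probe problem}
\begin{equation}\label{eq:probe}
\min\ \bigl\{F_{1/2}(x,B)-\mu\ip EB:\ x\in\cX,\ B\in\R^{d\times k},\ \norm B\le\Gamma\bigr\},\qquad\mu=\frac{96}{k\Gamma}.
\end{equation}
If the solution collects a good share of the reward $\ip EB$, the Gaussian can be widened along $E$. Otherwise the averaged gradient shows that $u$ is short in many nearby directions. All subproblems are handled by the solver of Appendix~\ref{app:solver}, with the estimates of Appendix~\ref{app:est}.

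\begin{algorithm}[ht]
\caption{Adaptive Gaussian smoothing (one run)}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Input:} accuracy $\epsilon\in(0,1)$. Put $\ell=\log_2(64d/\epsilon)$, $\Lambda=2^{13}$, $\alpha=2^{-10}\Lambda^{-2}$, $J=\lceil2^{10}\ell^2/\alpha\rceil$, $\Gamma=100J$ and $D=8d\Gamma^2\sqrt\ell$.
\STATE Set $c=0$, $A=I/D$, $h=2$.
\WHILE{$h>\epsilon/2$}
\STATE Set $\Sigma=I$.
\FOR{$J$ iterations}
\STATE Let $w_1\ge\dots\ge w_d$ be the eigenvalues of $\Lambda I-\Sigma$. Choose $k$ maximizing $kw_k^2$, let $E$ hold the first $k$ eigenvectors, and put $t=\alpha w_k$.
\STATE Solve \eqref{eq:probe}. Get $(\bar x,\bar B)$ and the average $\widehat Y$ of the estimates of $\nabla_BF_{1/2}$.
\IF{$\ip E{\bar B}\ge k\Gamma/32$}
\STATE \emph{Widen:} $X=\bar B/\Gamma$;\quad $c\leftarrow c+A\bar x/\Gamma$;\quad $A\leftarrow(1-1/\Gamma)A$;\quad $\Sigma\leftarrow\Sigma+tXX^\top$.
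\ELSE
\STATE Let $Q$ project onto the right singular vectors of $\widehat Y/\mu-E$ with singular value at most $\frac12$.
\STATE \emph{Localize:} $X=\frac2{3\mu}\widehat YQ$;\quad $U=(I+tXX^\top)^{1/2}$;\quad $A\leftarrow AU^{-1}$;\quad $\Sigma\leftarrow U\Sigma U$.
\ENDIF
\STATE Replace every eigenvalue of $\Sigma$ above $\Lambda$ by $\Lambda$.
\ENDFOR
\STATE \emph{Descend:} solve $\min_{x\in\cX}F_8(x,0)$ to get $\bar x$. Set $c\leftarrow c+A\bar x$, then $A\leftarrow\bigl((64AA^\top)^{-1}+\frac{D^2}{16}I\bigr)^{-1/2}$ and $h\leftarrow h/2$.
\ENDWHILE
\STATE Output $c$.
\end{algorithmic}
\end{algorithm}

\section{Main results}

We begin with the guarantee on networks, followed by the lower bound.

\begin{theorem}[Rate on networks]\label{thm:net}
Suppose that $N\ge d\ell^C$ and $M\le\sqrt\rho\,N/(d^{2/3}\ell^C)$. There is a decentralized algorithm after which all workers hold a point $\hat x$ with
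\[
\E[f(\hat x)-f(x^\star)]\le\ell^C\,\frac{(\sigma+LR)R}{\sqrt N}.
\]
\end{theorem}

\begin{theorem}[Lower bound for all algorithms]\label{thm:lower}
Suppose the graph contains two sets of at least $M/5$ workers at distance $\Delta\ge1$. Put $T=\lceil S/\Delta\rceil$, and assume $T\le d/(512\ell^2)$. For every randomized algorithm there is an instance, in which all the $f_i$ share the minimizer $x^\star$, such that
\[
\E[f(\hat x)-f(x^\star)]\ge\frac1C\min\Bigl\{\frac{LR^2}{T^2},\ \frac{\sigma R}{\sqrt N}\cdot\frac{d}{\ell^3T^{3/2}}\Bigr\}.
\]
The output $\hat x$ may depend on the replies of all workers. The same bound holds in the parallel model with $T$ batches.
\end{theorem}

\begin{corollary}[Critical parallelism]\label{cor:crit}
Let $L=R=\sigma=1$ and $\frac1M\sum_i\norm{\nabla f_i(x^\star)}^2\le1$. Put
\[
T_{\rm c}=\min\{N^{1/4},d^{2/3}\},\qquad M_{\rm c}=\sqrt\rho\,N/T_{\rm c}.
\]
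\begin{enumerate}[label=(\alph*)]
\item If $M\le M_{\rm c}/\ell^C$, then error $\ell^C/\sqrt N$ is attainable on every network with gap at least $\rho$.
\item Let $\rho\ge M^{-2}$ and $1\le q\le T_{\rm c}/\ell^C$. If $M\ge q\ell^CM_{\rm c}$, then on some $M$-worker network with gap at least $\rho$, every algorithm has worst-case error at least $q/\sqrt N$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $d\le N^{3/8}$, part (a) is Theorem~\ref{thm:net}. Otherwise it follows from \cite[Theorem~1]{kak}, which under these assumptions gives error $O(1/\sqrt N+M^2\log^2(2N/\rho)/(\rho N^2))$.

For (b), place the workers on a cycle and let each average uniformly over those within distance $k$. This matrix has gap $\Theta(k^2/M^2)$, and two opposite arcs of $\lceil M/5\rceil$ workers are $\Theta(M/k)$ hops apart. Take $k=\Theta(M\sqrt\rho)$, or the complete graph if $\rho$ is of constant order. Then $\Delta=\Omega(\rho^{-1/2})$ and $T=O(T_{\rm c}/(q\ell^C))$, and Theorem~\ref{thm:lower} applies.
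\end{proof}

If $T_{\rm c}$ is polylogarithmic, then $M_{\rm c}=\widetilde\Theta(\sqrt\rho N)$ is optimal for a simpler reason: with more workers, the two arcs never hear from each other. Note also that the linear-span bound of \cite{kak} already applies in dimension $d=N^{1/4}$, where Theorem~\ref{thm:net} allows $\sqrt\rho\,N^{5/6}$ workers. The span restriction there is thus essential.

Theorem~\ref{thm:net} is derived from the following result in the parallel model.

\begin{theorem}[Sample-optimal method with $d^{2/3}$ batches]\label{thm:par}
Let $f$ be convex, and let \eqref{eq:lip} hold for $\norm x\le2R$. Let $\epsilon\in(0,1)$ and $\ell=\log_2(64d/\epsilon)$. There is an algorithm that uses at most $d^{2/3}\ell^C$ batches, each of at most $\ell^C(\epsilon^{-2}+d)/d^{2/3}$ queries, and returns $\hat x$ with $\norm{\hat x}\le R$ and
\[
\E f(\hat x)-\min_{\norm x\le R}f(x)\le\epsilon VR.
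\]
\end{theorem}

\begin{theorem}[Lower bound for Lipschitz objectives]\label{thm:lip}
Let $T\le d/(512\ell^2)$. For every randomized algorithm with $T$ batches and $N$ queries, there is a convex $f$ with $\norm{x^\star}\le R$ and an oracle satisfying \eqref{eq:lip} such that
\[
\E[f(\hat x)-f(x^\star)]\ge\frac{VR}{C\ell^3\sqrt T}\,\min\Bigl\{1,\frac{\sqrt d}T\Bigr\}\min\Bigl\{1,\sqrt{\frac dN}\Bigr\}.
\]
\end{theorem}

Error $\widetilde O(VR/\sqrt N)$ therefore requires $\widetilde\Omega(\min\{N,(dN)^{1/3},d^{2/3}\})$ batches. The three terms are attained by SGD, by \cite{resque} and by Theorem~\ref{thm:par}, respectively.

The upper bounds are proved in Appendices~\ref{app:solver}--\ref{app:upper}, and the lower bounds in Appendices~\ref{app:lower}--\ref{app:lip}.

\subsection{Proof sketch}

\paragraph{Why the distance is $d$.}
The reward in \eqref{eq:probe} is spread over $k\le d$ directions. If widening fails, the gradient in $B$ is about $1/k$ in most of them. On the other hand, a Gaussian stretched along the segment from $c$ to $x^\star$ is always cheap. Comparing the two shows that $u$ has length $\widetilde O(k)$ in those directions. Either outcome of the probe reduces $\norm{\Lambda I-\Sigma}_F^2$ by a factor $1-\Omega(1/\ell)$.

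\paragraph{Why no samples are lost.}
In the current coordinates, the noise has size $1/(Dh)$ and the solution is at distance $D$. A subproblem thus costs about $h^{-2}$ samples. The certificate needs more care, because this many samples do not determine a Hessian in operator norm. We need it only along the single vector $u$. By symmetry of the Hessian, we can use an estimator whose error along any fixed vector is free of the dimension.

\paragraph{Why fewer batches fail.}
The hard function is a chain of $n\approx T$ hidden directions. A random perturbation could activate all its links at once. We prevent this by giving each link a dead zone proportional to the distance from a monotone cone. That distance depends on the hidden directions, but only through the isotonic regression of a random vector, which is tiny. The resulting leak in the gradient has norm $\widetilde O(n/d)$, while the optimality gap is $n^{-1/2}$. Noise of size $\sqrt N$ times the leak conceals it, which gives the factor $d/T^{3/2}$.

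\paragraph{What this sketch omits.}
The appendices show how the solver handles noise without bias. They also show how a memoryless oracle can conceal the leak without knowing how far the algorithm has progressed.

\paragraph{Discussion and limitations.}
Our bounds are tight only up to logarithmic factors, and we have not tried to make these or the constants small. The network algorithm relays raw samples, so its messages are far longer than the single vector of \cite{kak}. Its error involves $\sigma+LR$, so it matches the statistical rate only when $\sigma\gtrsim LR$. It also needs to know the problem parameters. Finally, the lower bounds rely on noise and on the sample budget. They do not determine the depth needed with exact gradients.

\appendix

\section{A ball-accelerated solver with a certificate}\label{app:solver}

\paragraph{Setup.}
Let $\Phi$ be a differentiable convex function on a Euclidean space. Let $\Theta\ni0$ be compact and convex, with $\norm\theta\le D_1$ on $\Theta$ and $D_1\ge1$. Assume $\Phi(0)-\min_\Theta\Phi\le100$.

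In one batch we may draw independent samples at an \emph{anchor} in $\Theta$. Each sample yields an unbiased estimate of $\nabla\Phi(q)$, with second moment at most $V_1^2$. The point $q\in\Theta$ may be chosen later, provided it is independent of that sample and within distance $\frac18$ of the anchor.

\paragraph{Algorithm.}
Given $p\in(0,1)$, put
\[
T_0=\lceil D_1^{2/3}\rceil,\quad n=\Bigl\lceil\frac{V_1^2D_1^2}{p^2T_0}\Bigr\rceil,\quad m_0=nT_0,\quad K=2^{10}m_0,\quad\eta=\frac{32D_1^2}{pK}.
\]
Start from $\theta=z=0$ and $m=m_0$. Repeat the following until $K$ inner steps have been made in total.
\begin{enumerate}
\item Draw $n$ samples at the anchor $\theta+(z-\theta)/T_0$, and set $w_1=z$.
\item For $j=1,2,\dots$, use sample $j$ to form an estimate $g_j$ of the gradient at $q_j=\theta+(w_j-\theta)/T_0$. Set $w_{j+1}=\Pi_\Theta(w_j-\eta g_j)$. Stop, with $k=j$, as soon as $j=n$, or the total reaches $K$, or $\norm{w_{j+1}-z}>T_0/8$. We call the last event an \emph{exit}.
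\item Update $\theta\leftarrow(m\theta+\sum_{j\le k}w_j)/(m+k)$, $z\leftarrow(z+w_{k+1})/2$ and $m\leftarrow m+k$.
\end{enumerate}
The stopping rule keeps every $q_j$ within $\frac18$ of its anchor. Let $\bar\theta$ be the final $\theta$, and number the inner steps consecutively. Let $\lambda_j$ be the tangent plane of $\Phi$ at $q_j$. Put $\bar\lambda=\frac1K\sum_j\lambda_j$, an affine minorant of $\Phi$. The errors $\xi_j=g_j-\nabla\Phi(q_j)$ are martingale differences, and we write $\bar\xi=\frac1K\sum_j\xi_j$.

\begin{lemma}[Solver guarantee]\label{lem:solver}
With probability at least $1-p$, the solver uses at most $2^{12}T_0/p$ batches and
\[
\Phi(\bar\theta)\le\min_\Theta\bar\lambda+\tfrac14,\qquad D_1\norm{\bar\xi}\le\tfrac14.
\]
\end{lemma}

\begin{proof}
Consider one batch, and mark updated quantities by a plus sign. Since $\lambda_j\le\Phi$ and $\lambda_j(q_j)=\Phi(q_j)$,
\[
T_0\bigl(\Phi(q_j)-\Phi(\theta)\bigr)\le\lambda_j(w_j)-\Phi(\theta).
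\]
The point $\theta^+$ is a convex combination that gives each $q_j$ weight $T_0/(m+k)$ and gives the rest to $\theta$. This is valid because $kT_0\le m$. Hence
\begin{equation}\label{eq:s1}
m^+\Phi(\theta^+)\le m\Phi(\theta)+\sum_{j\le k}\lambda_j(w_j).
\end{equation}
Let $e=\norm{w_{k+1}-z}^2$. For any $y\in\Theta$, the usual bound for projected gradient steps and the midpoint identity give
\begin{align}
2\eta\sum_{j\le k}\ip{g_j}{w_j-y}-\eta^2\sum_{j\le k}\norm{g_j}^2
&\le\norm{z-y}^2-\norm{w_{k+1}-y}^2\notag\\
&=2\norm{z-y}^2-2\norm{z^+-y}^2-\frac e2.\label{eq:s2}
\end{align}
Sum \eqref{eq:s1} and \eqref{eq:s2} over the batches, and use $\lambda_j(w_j)=\lambda_j(y)+\ip{g_j-\xi_j}{w_j-y}$. For all $y\in\Theta$ simultaneously, we obtain
\begin{equation}\label{eq:s3}
\Phi(\bar\theta)+\frac{\sum e}{4\eta K}\le\bar\lambda(y)+\frac{m_0}K\bigl(\Phi(0)-\Phi(\bar\theta)\bigr)+\mathcal E,
\end{equation}
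where
\[
\mathcal E=\frac{D_1^2}{\eta K}+\frac\eta{2K}\sum_j\norm{g_j}^2+\frac1K\Bigl|\sum_j\ip{\xi_j}{w_j}\Bigr|+D_1\norm{\bar\xi}.
\]
Since $K\ge2^{10}V_1^2D_1^2/p^2$, we have $\E\,\mathcal E\le p(\frac1{32}+\frac1{64}+\frac1{32}+\frac1{32})\le p/8$. So $\mathcal E\le\frac18$ with probability at least $1-p$. The middle term on the right of \eqref{eq:s3} is at most $100/2^{10}\le\frac18$. This proves both inequalities.

Taking $y=\bar\theta$ in \eqref{eq:s3} gives $\sum e\le\eta K=32D_1^2/p$. Each exit contributes more than $T_0^2/64$, so there are at most $2^{11}T_0/p$ exits. At most $2^{10}T_0+1$ batches end in another way.
\end{proof}

\section{Gradient estimates via reweighting}\label{app:est}

Let $\varphi$ be convex, with a stochastic subgradient oracle of second moment at most $V_0^2$. Fix $a\ge\frac12$. The function $F_a$ is smooth and jointly convex. Gaussian integration by parts gives
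\[
\nabla_BF_a=HB,\qquad H:=\nabla_x^2F_a=\tfrac1a\,\E\bigl[g\,\nabla\varphi(x+ag+Bg')^\top\bigr],
\]
where the last expression uses the symmetry of $H$.

A sample at the anchor $(x_0,B_0)$ consists of $g$, $g'$ and the reply $G$ at $x_0+ag+B_0g'$. For a target $(x,B)$, define
\[
\delta=\frac{x-x_0+(B-B_0)g'}a,\qquad w=e^{\ip g\delta-\norm\delta^2/2},\qquad\tilde g=g-\delta,\qquad Y=\frac wa\,\tilde g\,G^\top B.
\]

\begin{lemma}[Reweighted estimates]\label{lem:est}
If $\norm{x-x_0}\le\frac18$ and $\norm{B-B_0}_F\le\frac18$, then $wG$ and $Y$ are unbiased for $\nabla_xF_a(x,B)$ and $\nabla_BF_a(x,B)$. Moreover, for every fixed vector $v$,
\[
\E\norm{wG}^2\le2V_0^2,\qquad\E\norm{Y^\top v}^2\le8\norm B^2V_0^2\norm v^2.
\]
In particular, $\E\norm Y_F^2\le8d\norm B^2V_0^2$.
\end{lemma}

\begin{proof}
The query point equals $x+a\tilde g+Bg'$. Given $g'$, reweighting by $w$ makes $\tilde g$ standard Gaussian, which proves unbiasedness. Reweighting by $w^2e^{-\norm\delta^2}$ gives $\tilde g$ the law $N(\delta,I)$. So for a unit vector $v$, both $\E[w^2\mid g']$ and $\E[w^2\ip{\tilde g}v^2\mid g']$ are at most $e^{\norm\delta^2}(1+\norm\delta^2)\le e^{2\norm\delta^2}$.

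Now $\norm\delta^2\le\frac18+8\norm{(B-B_0)g'}^2$. If $s_i$ are the singular values of $B-B_0$, then
\[
\E e^{2\norm\delta^2}\le e^{1/4}\prod_i(1-32s_i^2)^{-1/2}\le e^{1/4}\sqrt2<2.
\]
The bounds follow from $\E[\norm G^2\mid g,g']\le V_0^2$ and $a^{-2}\le4$.
\end{proof}

\section{Proofs of the upper bounds}\label{app:upper}

We use the notation of Section~\ref{sec:alg}. For now, assume that \eqref{eq:lip} holds on all of $\R^d$. By Jensen's inequality, the Gaussian mean of a convex function is nondecreasing in the covariance. We use this fact repeatedly.

The following hold on every execution: $\norm c\le1$, $\norm A\le4/D$, $I\preceq\Sigma\preceq\Lambda I$, $t\le1$ and $\norm X\le1$. In particular, $\varphi$ is $V_0$-Lipschitz and its oracle has second moment at most $V_0^2$, where $V_0=4/(Dh)$.

We run the solver in the variable $\theta=(x,\sqrt d\,B)$, with
\[
D_1=3D,\qquad V_1^2=20\Gamma^2V_0^2+2/d,\qquad p=\frac1{8\ell(J+1)}.
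\]
These values are valid for both kinds of subproblem, by Lemma~\ref{lem:est} and because $\mu^2k\le1$. A run is aborted, and outputs $0$, if a solver call exceeds $2^{12}T_0/p$ batches.

\begin{lemma}[Widen or localize]\label{lem:probe}
Suppose that $\E\varphi(\Sigma^{1/2}g)\le2$ and $\norm u\le2D$. With probability at least $1-2p$, the probe succeeds in the following sense:
\begin{enumerate}[label=(\al)]
\item[(a)] $\norm{E^\top X}_F^2\ge2^{-10}k$;
\item[(b)] if the algorithm widens, then $F_{1/2}(\bar x,\bar B)\le99$;
\item[(c)] if the algorithm localizes, then $\norm{X^\top u}\le D/\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F=F_{1/2}$. On the feasible set, $F(x,B)\ge\varphi(x)\ge0$ and $|\mu\ip EB|\le96$. Also $F(0,0)\le2$. So Lemma~\ref{lem:solver} applies.

\paragraph{Step 1: the certificate.}
Write $\bar\lambda(x,B)=b(x)+\ip{\bar Y-\mu E}B$, with $b$ affine. Then
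\begin{equation}\label{eq:minor}
b(x)+\ip{\bar Y}B\le F(x,B)\qquad\text{for all }x\text{ and }B.
\end{equation}
By Lemma~\ref{lem:solver} and the duality of the operator and nuclear norms,
\begin{equation}\label{eq:dual}
F(\bar x,\bar B)-\mu\ip E{\bar B}+\Gamma\norm{\bar Y-\mu E}_1\le\min_{\cX}b+1\le3.
\end{equation}
This proves (b), and also $\min_\cX b\ge-97$. The bound on $\bar\xi$ gives
\[
\Gamma\norm{\widehat Y-\bar Y}_1\le\Gamma\sqrt k\,\norm{\widehat Y-\bar Y}_F\le\Gamma\sqrt{kd}/D_1\le1.
\]
The vector $u$ is fixed before the probe starts. Lemma~\ref{lem:est} and the martingale property therefore give $\E\norm{(\widehat Y-\bar Y)^\top u}^2\le32\Gamma^2V_0^2D^2/K\le p$. Outside a further event of probability $p$,
\begin{equation}\label{eq:noiseu}
\norm{(\widehat Y-\bar Y)^\top u}\le1.
\end{equation}

\paragraph{Step 2: proof of (a).}
If the algorithm widens, then $\norm{E^\top X}_F^2\ge\ip EX^2/k\ge2^{-10}k$. Otherwise $\mu\ip E{\bar B}\le3$, so \eqref{eq:dual} gives $\Gamma\norm{\bar Y-\mu E}_1\le6$. Hence $\norm{\widehat Y/\mu-E}_1\le7k/96\le k/8$, and $Q$ has rank at least $3k/4$. For $v$ in the range of $Q$ we have $\norm{E^\top Xv}\ge\norm v/3$. Thus $\norm{E^\top X}_F^2\ge k/12$.

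\paragraph{Step 3: proof of (c).}
For $s\in[0,\frac12]$, convexity and $\varphi(u)=0$ give
\[
\E\varphi(su+\tfrac12g)\le\tfrac12\E\varphi(g)+(\tfrac12-s)\varphi(0)\le2.
\]
The left side is $(8/h)$-Lipschitz in $s\in\R$, and $8/h\le e^\ell$. Let $v\in\R^k$ be a unit vector, and put $s_0=1/(6\sqrt\ell)$. With $\zeta\sim N(0,1)$,
\[
F(u/4,s_0uv^\top)\le2+e^\ell\,\E\bigl(s_0|\zeta|-\tfrac14\bigr)_+\le2+e^\ell e^{-1/(32s_0^2)}\le3.
\]
Since $u/4\in\cX$, inequality \eqref{eq:minor} yields $s_0\,u^\top\bar Yv\le100$. Maximizing over $v$ and using \eqref{eq:noiseu}, we get $\norm{\widehat Y^\top u}\le601\sqrt\ell$. Therefore $\norm{X^\top u}\le5d\Gamma\sqrt\ell\le D/\Gamma$.
\end{proof}

\begin{lemma}[One phase]\label{lem:phase}
Suppose that \eqref{eq:inv} holds at the start of a phase, and that its probes and its descent succeed. Then \eqref{eq:inv} holds at the end of the phase.
\end{lemma}

\begin{proof}
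Call $\E\varphi(\Sigma^{1/2}g)$ the \emph{cost}. Initially the cost is at most $1$ and $\norm u\le D$.

\paragraph{Step 1: cost and distance stay bounded.}
Consider a widening step. With independent standard Gaussians $g_1,g_2,g_3$, let
\[
Z=(1-\Gamma^{-1})\Sigma^{1/2}g_1+\Gamma^{-1}\bigl(\bar x+\tfrac12g_2+\bar Bg_3\bigr).
\]
In the old coordinates, the new Gaussian has the same mean as $Z$. Its covariance $(1-\Gamma^{-1})^2(\Sigma+tXX^\top)$ is at most that of $Z$. By convexity and Lemma~\ref{lem:probe}(b), the cost grows by at most $99/\Gamma$. The new distance is at most $(\norm u+2D/\Gamma)/(1-\Gamma^{-1})\le\norm u+5D/\Gamma$.

A localizing step leaves $A\Sigma A^\top$, and hence the cost, unchanged. It adds $t\norm{X^\top u}^2\le(D/\Gamma)^2$ to $\norm u^2$. Clipping $\Sigma$ cannot increase the cost. Since $\Gamma=100J$, the hypotheses of Lemma~\ref{lem:probe} hold throughout the loop and after it.

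\paragraph{Step 2: the covariance grows.}
For symmetric $\Sigma$, let $\Psi(\Sigma)=\norm{(\Lambda I-\Sigma)_+}_F^2$. Clipping does not change $\Psi$. At the start of an iteration put $W=\Lambda I-\Sigma$. The choice of $k$ gives $\Psi(\Sigma)\le kw_k^2\sum_{i\le d}1/i\le\ell kw_k^2$.

Before clipping, the updated matrix has the same eigenvalues as $\Sigma+\Xi$. Here $\Xi=tXX^\top$ after widening, and $\Xi=t\Sigma^{1/2}XX^\top\Sigma^{1/2}$ after localizing. Since $\Sigma^{1/2}W\Sigma^{1/2}\succeq W\succeq w_kEE^\top$, in both cases
\[
\ip W\Xi\ge2^{-10}\alpha kw_k^2,\qquad\norm\Xi_F^2\le t^2\Lambda^2k=2^{-10}\alpha kw_k^2.
\]
Hence $\Psi(\Sigma+\Xi)\le\norm{W-\Xi}_F^2\le(1-2^{-10}\alpha/\ell)\Psi(\Sigma)$. After $J$ iterations, $\Psi\le d\Lambda^2e^{-\ell}\le\Lambda^2/4$. So $\Sigma\succeq64^2I$, and $\E\varphi(64g)\le2$.

\paragraph{Step 3: descent.}
We have $F_8(0,0)\le2$, so Lemma~\ref{lem:solver} applies. By convexity, $F_8(\frac78u,0)\le\frac18\E\varphi(64g)\le\frac14$. Thus $F_8(\bar x,0)\le\frac12$. The new matrix $A_+$ satisfies $A_+^2\preceq64AA^\top$ and $\norm{A_+}\le4/D$. This gives the first and third conditions of \eqref{eq:inv} at level $h/2$. Finally,
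\[
\norm{A_+^{-1}(x^\star-c_+)}^2=\frac{\norm{u-\bar x}^2}{64}+\frac{D^2}{16}\norm{x^\star-c_+}^2\le\frac{D^2}4+\frac{D^2}4.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:par}}

Rescale so that $R=V=1$.

\paragraph{Stage 1: one run.}
The initial state satisfies \eqref{eq:inv}. There are at most $\ell$ phases, and so at most $\ell(J+1)$ solver calls. With probability at least $\frac34$ they all succeed. In that case Lemma~\ref{lem:phase} and Jensen's inequality give $f(c)-f^\star\le\epsilon/2$.

We have $d\le D\le d\ell^C$ and $V_1^2D_1^2\le\ell^C(\epsilon^{-2}+d)$. The number and size of the batches are therefore as claimed.

\paragraph{Stage 2: the local moment bound suffices.}
Suppose \eqref{eq:lip} is known only for $\norm x\le2$. Replace $f$ by $\min_{\norm y\le2}\{f(y)+\norm{x-y}\}$. This function is convex and $1$-Lipschitz, and it agrees with $f$ on that ball. Give it an exact oracle outside the open ball.

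Each query is a point of the unit ball plus a centered Gaussian with covariance at most $(8\Gamma/D)^2I$. It leaves the open ball of radius $2$ with probability at most $\Pr[\norm g\ge d\Gamma]\le e^{-\Gamma}$. A run makes fewer than $e^\Gamma/4$ queries. We abort if any of them leaves the ball. A run then succeeds with probability at least $\frac12$.

\paragraph{Stage 3: expected error.}
Make $m=\lceil\log_2(8/\epsilon)\rceil$ independent runs, with outputs $c_i$. For $s$ uniform on $[0,1]$, the variable $\ip{G(sc_i,\xi)}{c_i}$ has mean $f(c_i)-f(0)$ and second moment at most $1$. Average $\lceil64m/\epsilon^2\rceil$ copies for each $i$, spread over $\lceil d^{2/3}\rceil$ batches. Return the $c_i$ with the smallest average.

The largest estimation error has mean at most $\epsilon/8$. So the expected gap is at most $\epsilon/2+2\cdot2^{-m}+\epsilon/4\le\epsilon$. \qed

\subsection{Proof of Theorem~\ref{thm:net}}

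A Chebyshev polynomial in $P$ of degree $O(\rho^{-1/2}\log2M)$ is within $1/(2M)$ of the averaging matrix. Its entries are then all positive, so $\diam=O(\ell/\sqrt\rho)$. Any data, including a common random seed, can be shared with all workers in $\diam$ rounds.

In the first $\lfloor S/4\rfloor$ rounds every worker samples at $0$. The workers then share the overall average $\bar g$. Its error $e=\bar g-\nabla f(0)$ satisfies $\E\norm e^2\le8\sigma^2/N$. Condition on $\bar g$, and for a uniformly random worker $i$ define
\[
\widehat G(x)=G_i(x,\xi)-G_i(0,\xi')+\bar g.
\]
This is an unbiased oracle for $\hat f=f+\ip e\cdot$. On $\norm x\le2R$ it satisfies \eqref{eq:lip} with the known value $V=2\sigma+2LR+\norm{\bar g}$. Also $\E V\le3(\sigma+LR)$.

All workers simulate the algorithm of Theorem~\ref{thm:par} on $\hat f$, with $\epsilon=\ell^{C_1}/\sqrt N$. Suppose it uses $T$ batches of $n$ queries. For a large constant $C_1$, the assumption $N\ge d\ell^C$ ensures $nT\le N/16$.

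Each query is answered by its random worker, and the replies are shared after each batch. By a Chernoff bound, with probability at least $1-1/N$ no worker ever receives more than $2n/M+4\ell$ queries in a batch. If this fails, output $0$. The number of rounds is at most
\[
S/4+\diam+T\bigl(4n/M+8\ell+\diam+2\bigr),
\]
which is at most $S$ by the assumption on $M$. The expected error is at most $\epsilon R\,\E V+2R\,\E\norm e+LR^2/N$. \qed

\section{A lower bound for all randomized algorithms}\label{app:lower}

We first work with $R=1$. Let $n$ be the power of two with $4T<n\le8T$, and put
\[
\kappa=4\sqrt{\ell/d},\qquad a=1/\sqrt n,\qquad\beta_b=\kappa\sqrt{n\ell/b}\quad(b=1,2,4,\dots,n).
\]
The assumption on $T$ gives $\beta_b\le\frac12$, $\kappa^2n\le1$ and $n\le d/2$.

Let $v_1,\dots,v_n$ be a uniformly random orthonormal family. Write $x_i=\ip{v_i}x$, and let $P_t$ project onto the orthogonal complement of $v_1,\dots,v_t$. Put $\pi_j=v_1+\dots+v_j$ and $x^\circ=-a\pi_n$, a unit vector. For a parameter $\delta>0$, define
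\[
\cK_t=\operatorname{cone}\{-\pi_j:j\le t\},\qquad y_t(x)=x-\Pi_{\cK_t}x,\qquad r_t(x)=\sqrt{\norm{y_t(x)}^2+\delta^2},
\]
with $\cK_0=\{0\}$. Each $r_t$ is convex, and its gradient $y_t/r_t$ is $(1/\delta)$-Lipschitz. We abbreviate $y=y_n$ and $r=r_n$.

\subsection{The wall leaks little}

Call an integer interval $(i,j]\subseteq(0,n]$ \emph{atypical} for $x$ if
\[
|x_{i+1}+\dots+x_j|>\kappa\sqrt{j-i}\,\norm{P_ix}.
\]
Let $t_b(x)$ be the largest right endpoint of an atypical interval of length at most $b$, or $0$ if there is none.

\begin{lemma}[Truncating the cone]\label{lem:cone}
Let $t=t_b(x)$, $z=P_tx$ and $\beta=\beta_b$. Then $|x_i|\le2\kappa r$ for all $i>t$, and
\[
0\le\log(r_t/r)\le\beta^2,\qquad\norm{y/r-y_t/r_t}\le2\beta.
\]
\end{lemma}

\begin{proof}
Split $(t,t+j]$ into at most $n/b$ intervals of length at most $b$. None of them is atypical. By Cauchy--Schwarz,
\[
|x_{t+1}+\dots+x_{t+j}|\le\kappa'\sqrt j,\qquad\kappa':=\kappa\sqrt{n/b}\,\norm z.
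\]
Let $q$ be the projection of $x$ onto $\operatorname{cone}\{-(\pi_{t+j}-\pi_t):1\le j\le n-t\}$. Write $q=-\sum_j\alpha_j(\pi_{t+j}-\pi_t)$ with $\alpha_j\ge0$. Then
\[
\norm q^2=\ip xq\le\kappa'\sum_j\alpha_j\sqrt j=\kappa'\sum_i|q_{t+i}|\bigl(\sqrt i-\sqrt{i-1}\bigr)\le\kappa'\sqrt\ell\,\norm q.
\]
Thus $\norm q\le\beta\norm z\le\beta r_t$.

By Moreau's decomposition, $y_t$ is the projection of $x$ onto the polar cone
\[
\cK_t^\circ=\{w:\ip w{\pi_j}\ge0\text{ for all }j\le t\}.
\]
We claim that $y_t-q\in\cK_n^\circ$. For $j\le t$, the vector $q$ is orthogonal to $\pi_j$. For $j>t$,
\[
\ip{y_t-q}{\pi_j}=\ip{y_t}{\pi_t}+\ip{x-q}{\pi_j-\pi_t}\ge0.
\]
This proves the claim. Since also $y\in\cK_t^\circ$ and $q\perp x-y_t$,
\[
\norm{x-y_t}^2+\norm{y-y_t}^2\le\norm{x-y}^2\le\norm{x-y_t}^2+\norm q^2.
\]
Hence $\norm{y-y_t}\le\beta r_t$. Using $\norm{y_t}^2=\norm x^2-\norm{x-y_t}^2$, and the same identity for $y$, we also get $0\le r_t^2-r^2\le\beta^2r_t^2$.

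As $\beta\le\frac12$, this gives the bound on $\log(r_t/r)$. It also gives $\norm z\le2r$, so $|x_i|\le\kappa\norm z\le2\kappa r$ for $i>t$. Finally, $\norm{y/r-y_t/r_t}\le\norm{y-y_t}/r_t+(1-r/r_t)\le2\beta$.
\end{proof}

\subsection{The hard functions}

Define
\[
\phi(u)=\begin{cases}5,&u\le4,\\ 5+(u-4)^2/4,&4\le u\le6,\\ u,&u\ge6,\end{cases}\qquad\chi(u)=\phi(u)-u\phi'(u).
\]
The function $\phi$ is convex, with $\phi(u)\ge\max\{5,u\}$, $0\le\phi'\le1$ and $0\le\chi\le5$. Hence $(w,s)\mapsto s\phi(w/s)$ is convex and nondecreasing in each argument for $s>0$.

Both $\phi'$ and $\chi$ are constant on each side of $[4,6]$. As functions of $\log u$, they have Lipschitz constants $3$ and $18$. So in the setting of Lemma~\ref{lem:cone}, for every $w\in\R$,
\begin{equation}\label{eq:weights}
|\phi'(w/r)-\phi'(w/r_t)|\le3\beta^2,\qquad|\chi(w/r)-\chi(w/r_t)|\le18\beta^2.
\end{equation}

Set $\delta=a/(35n\kappa)$, and use the conventions $x_0=-a$ and $v_0=0$. For $e\in\{0,1\}$, let
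\[
\psi^e(x)=\sum_{i\equiv e}\kappa r\,\phi(u_i),\qquad u_i=\frac{x_i-x_{i-1}}{\kappa r},
\]
where the sum is over $1\le i\le n$ of parity $e$. These functions are convex, with
\begin{equation}\label{eq:grad}
\nabla\psi^e=\sum_{i\equiv e}\phi'(u_i)(v_i-v_{i-1})+\kappa\sum_{i\equiv e}\chi(u_i)\,\frac yr.
\end{equation}
Let $g^e_t(x)$ be the right side of \eqref{eq:grad} with $(y_t,r_t)$ in place of $(y,r)$, and with $u_i$ set to $0$ for $i>t+1$. It depends only on $v_1,\dots,v_t$, and also on $v_{t+1}$ if $t+1\equiv e$.

\begin{lemma}[Properties of the construction]\label{lem:hard}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Each $\psi^e$ is $O(n^{3/2})$-smooth and is minimized at $x^\circ$.
\item If $|x_n|\le2\kappa r(x)$, then $(\psi^0+\psi^1)(x)-(\psi^0+\psi^1)(x^\circ)\ge a/2$.
\item For all $x$ and $b$, we have $\norm{\nabla\psi^e(x)-g^e_{t_b(x)}(x)}\le Z\sqrt{n/b}$, where $Z=13\kappa^2n\ell$.
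\end{enumerate}
\end{lemma}

\begin{proof}
(a) At $x^\circ$ we have $r=\delta$ and all $u_i=0$, so every summand takes its least value $5\kappa\delta$. The gradient is locally Lipschitz, and almost everywhere
\[
\nabla^2\psi^e=\sum_{i\equiv e}\frac{\phi''(u_i)}{\kappa r}\,(v_i-v_{i-1}-\kappa u_i\nabla r)^{\otimes2}+\kappa\sum_{i\equiv e}\chi(u_i)\nabla^2r.
\]
The vectors $v_i-v_{i-1}$ of one parity are orthogonal. Also $\phi''\le\frac12$, and $\phi''$ vanishes outside $[4,6]$. Since $\kappa^2n\le1$, the norm is at most $23/(\kappa\delta)=805n^{3/2}$.

(b) The bound $\phi(u)\ge u$ and telescoping give $\psi^0+\psi^1\ge x_n+a\ge a-2\kappa r$. The bound $\phi\ge5$ gives $\psi^0+\psi^1\ge5\kappa r$. Together these imply $\psi^0+\psi^1\ge5a/7$. The minimum value is $5n\kappa\delta=a/7$.

(c) Let $t=t_b(x)$. Lemma~\ref{lem:cone} gives $u_i\le4$ for $i>t+1$, so setting these to $0$ changes nothing. By \eqref{eq:weights} and Lemma~\ref{lem:cone}, the difference has norm at most
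\[
3\sqrt n\,\beta_b^2+\frac{\kappa n}2\bigl(18\beta_b^2+10\beta_b\bigr)\le13\kappa n\sqrt\ell\,\beta_b=Z\sqrt{n/b},
\]
where we used $\sqrt n\,\beta_b\le\kappa n\sqrt\ell$.
\end{proof}

\subsection{An oracle that conceals the leak}

Write $g^{(b)}=g^e_{t_b(x)}(x)$ for $b\le n$, and $g^{(2n)}=\nabla\psi^e(x)$. Each call draws independent Bernoulli variables $\xi_b$ with means $p_b=\min\{1,n/(120bN\ell)\}$. It returns
\begin{equation}\label{eq:oracle}
G^e(x,\xi)=g^{(1)}+\sum_{b=1,2,4,\dots,n}\frac{\xi_b}{p_b}\bigl(g^{(2b)}-g^{(b)}\bigr).
\end{equation}
The mean telescopes to $\nabla\psi^e(x)$. There are at most $\ell$ levels, so Lemma~\ref{lem:hard}(c) bounds the variance by
\begin{equation}\label{eq:var}
\sum_b\Bigl(\frac1{p_b}-1\Bigr)\frac{4Z^2n}b\le480Z^2\ell^2N.
\end{equation}

\begin{lemma}[Slow progress]\label{lem:progress}
Consider an algorithm that makes at most $2N$ sequential queries to $G^0$ and $G^1$. Suppose the choice of oracle is fixed in advance and forms at most $2T$ runs of equal type. With probability at least $0.8$, the output satisfies $|\hat x_n|\le2\kappa r(\hat x)$.
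\end{lemma}

\begin{proof}
Define a counter $\tau$, starting at $0$, from the oracle seeds alone. If a call has some $\xi_b=1$, add $2b$ for the largest such $b$. Otherwise, if the call has type $e$ and $\tau+1\equiv e$, add $1$.

An increment of the second kind occurs at most once per run, plus once after each increment of the first kind. The final value is therefore at most $2T+\sum3b\,\xi_b$, where the sum is over all calls and levels. This sum has mean at most $n/20$, and $2T<n/2$. So $\tau<n$ throughout with probability at least $0.9$. Fix such seeds, and fix the algorithm's own randomness.

Say that $x$ is \emph{$\tau$-fresh} if no interval $(i,j]$ with $i\ge\tau$ is atypical. Consider a surrogate execution in which $t_b$ is computed using only intervals with $i<\tau$. Those of length at most $b$ end by $\tau+b-1$. So the surrogate $g^{(b)}$ uses only $v_1,\dots,v_{\tau+b}$. The surrogate $g^{(1)}$ uses $v_{\tau+1}$ only if $\tau+1\equiv e$. By induction, each surrogate query, and the surrogate output, is a function of $v_1,\dots,v_\tau$ for the current $\tau$.

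Let $i\ge\tau$. Given $v_1,\dots,v_i$, the vector $(\pi_j-\pi_i)/\sqrt{j-i}$ is uniform on the unit sphere of a space of dimension at least $d/2$. So $(i,j]$ is atypical with probability at most $2e^{-\kappa^2d/4}=2e^{-4\ell}$. A union bound over at most $(2N+1)n^2$ pairs of a point and an interval shows that all these points are fresh with probability at least $0.9$.

On this event the real and surrogate executions coincide. Moreover $|\hat x_n|\le\kappa\norm{P_{n-1}\hat x}\le\kappa(|\hat x_n|+r(\hat x))$, and the claim follows since $\kappa\le\frac12$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $\mathcal V_0$ and $\mathcal V_1$ be the two sets of workers. For $i\in\mathcal V_e$, put
\[
f_i(x)=\frac M{2|\mathcal V_e|}\,\omega R\,\psi^e(x/R),\qquad\omega=\frac1C\min\Bigl\{\frac{LR}{n^{3/2}},\ \frac{\sigma d}{n\ell^3\sqrt N}\Bigr\},
\]
and scale the oracle \eqref{eq:oracle} accordingly. The other workers get the zero function and the zero oracle. By Lemma~\ref{lem:hard}(a), each $f_i$ is $L$-smooth and is minimized at $Rx^\circ$. By \eqref{eq:var} and $Z=208n\ell^2/d$, each variance is at most $\sigma^2$.

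Divide time into $T$ epochs of $\Delta$ rounds. Within an epoch, a reply obtained in one set cannot affect a query in the other. We may thus simulate each epoch by one run of queries to $G^0$ followed by one run to $G^1$, padding with dummy queries. Lemmas~\ref{lem:progress} and~\ref{lem:hard}(b) give a gap of at least $\omega Ra/4$ with probability at least $0.8$. Averaging over the $v_i$ yields a fixed instance with the claimed expected error.

In the parallel model, use the function $\frac{\omega R}2(\psi^0+\psi^1)(x/R)$, and answer each query by calling both oracles. This makes $2N$ calls in $2T$ runs, so the same argument applies. \qed

\section{The Lipschitz case}\label{app:lip}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
We keep the notation of Appendix~\ref{app:lower}, but replace the chain by Nemirovski's function \cite{nem}. Put $s=\max\{1,32\kappa n\}$, $\gamma=a/(8n)$ and $\delta=a/(40s)$, and define
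\[
\mathcal N(x)=a+\max_{1\le i\le n}(x_i-i\gamma),\qquad\psi(x)=sr\,\phi(u),\qquad u=\frac{\mathcal N(x)}{sr}.
\]
The function $\psi$ is convex. It is minimized at $x^\circ$, with value $5s\delta=a/8$. If $i^\star$ is the least maximizing index, then $\phi'(u)v_{i^\star}+s\chi(u)y/r$ is a subgradient, of norm at most $6s$. Let $g_t$ be this expression computed with $(y_t,r_t)$ and with the maximum restricted to $i\le t+1$.

\paragraph{Truncation.}
Let $t=t_b(x)$. Points of $\cK_n$ have nonpositive coordinates, so $\mathcal N\le a+r$. If $r\ge a/(3s)$, then $u\le4$ in both the full and the truncated expression. Otherwise, Lemma~\ref{lem:cone} gives $|x_i|\le2\kappa r\le\gamma/4$ for $i>t$. Then $i^\star\le t+1$, and restricting the maximum changes nothing. In either case, the two expressions differ by at most
\[
3\beta_b^2+s(18\beta_b^2+10\beta_b)\le Z\sqrt{n/b},\qquad Z:=21s\kappa\sqrt\ell.
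\]
Build the oracle \eqref{eq:oracle} from these vectors. By \eqref{eq:var}, its root mean square is at most
\[
V':=6s+22Z\ell\sqrt N=O\Bigl(\ell^3\max\bigl\{1,T/\sqrt d\bigr\}\max\bigl\{1,\sqrt{N/d}\bigr\}\Bigr).
\]

\paragraph{Progress.}
Update the counter of Lemma~\ref{lem:progress} once per batch. Add $2b$ for the largest $b$ with $\xi_b=1$ in that batch, or add $1$ if there is none. The final value is at most $T+\sum2b\,\xi_b$. Since $g_t$ depends only on $v_1,\dots,v_{t+1}$, every surrogate query is again a function of $v_1,\dots,v_\tau$. The rest of that proof is unchanged. So $|\hat x_n|\le2\kappa r(\hat x)$ with probability at least $0.8$.

\paragraph{Gap.}
On this event, if $r(\hat x)\ge a/(3s)$, then $\psi(\hat x)\ge5sr\ge a$. Otherwise $\psi(\hat x)\ge\mathcal N(\hat x)\ge a-n\gamma-\gamma/4\ge3a/4$. In both cases the gap is at least $a/2$. Taking $f(x)=(VR/V')\,\psi(x/R)$ and averaging over the $v_i$ proves the theorem.
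\end{proof}

\end{document}
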